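# The aliasing problem for diffusions on compact spaces, and minimax rates from low-frequency data in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffusion observed at a fixed spacing $\tau$ reveals only its transition operator $e^{\tau L}$. The aliasing problem asks what this operator determines about $L$. We solve it for elliptic diffusions on compact manifolds, with or without a reflecting boundary, without assuming reversibility or small $\tau$. The diffusion matrix is always determined. For smooth coefficients we list all aliases, and we show that the drift is determined if and only if $L$ has no continuous symmetry. We then find the minimax rates for estimating sufficiently smooth coefficients in every dimension.

## 1. Introduction

Let $M$ be a compact connected smooth manifold of dimension $d$, with smooth and possibly empty boundary. A *generator* is an operator given in local coordinates by
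$$L=a:\nabla^2+b\cdot\nabla ,$$
where $a$ is Lipschitz and positive definite, and $b$ is bounded. Equivalently, $L=\Delta_g+B$, where $g=a^{-1}$ is a Riemannian metric and $B$ is a bounded vector field. Its domain is
$$\operatorname{dom}L=\{u\in H^2(M): n\cdot a\nabla u=0\text{ on }\partial M\},$$
where $n$ is a fixed conormal. It generates the diffusion $dX=b\,dt+\sqrt{2a}\,dW$ with conormal reflection.

Write $P_t=e^{tL}$. The law of the stationary chain $X_0,X_\tau,X_{2\tau},\dots$ carries exactly the information in $P=P_\tau$. A generator $L'$ is an *alias* of $L$ if $e^{\tau L'}=e^{\tau L}$. We call $L$ *identified* if it is its only alias.

### 1.1 Previous results

**Identification.** Phillips [17] and Hansen and Sargent [10] analysed aliasing for linear Gaussian models. Hansen and Scheinkman [11] showed that a reversible process is identified among reversible processes, because $\tau L$ is then the self-adjoint logarithm of $P$. Nickl [16] proved identification and stability for $L=\nabla\cdot(f\nabla)$ with scalar $f$.

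Without reversibility the eigenvalues are complex, and each is known only modulo $2\pi i/\tau$. Existing work uses random sampling times [4], proves consistency only up to aliasing [14], or, for deterministic systems, assumes fast enough sampling [19]. Crommelin and Vanden-Eijnden [3] fit nonreversible coefficients to eigenpairs numerically. I know of no general identification theorem for nonreversible diffusions at an arbitrary fixed $\tau$, even for the diffusion matrix alone.

**Rates.** For $d=1$ and $(a,b)\in H^\alpha\times H^{\alpha-1}$, Gobet, Hoffmann and Reiß [7] found the minimax rates from $N$ observations. They are $N^{-\alpha/(2\alpha+3)}$ for $a$ and $N^{-(\alpha-1)/(2\alpha+3)}$ for $b$.

For $d\ge2$, the best result I know is due to Alberti, Barnes, Jambhale and Nickl [1], building on [16]. It gives the $L^1$ rate $N^{-(\alpha-1)/(2\alpha+2+d)}$ for $L=\nabla\cdot(f\nabla)$, with $f\in H^\alpha$ known near the boundary. The minimax lower bounds stated in [1, 16] concern $P$ rather than $f$. Anisotropic models are listed as future work in [6].

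### 1.2 The aliasing theorem

A *symmetry* of $L$ is a nonzero $C^2$ vector field $V$, tangent to $\partial M$, such that $[V,L]=0$ as a differential operator. We write $\exp(tV)$ for the flow of $V$. For a diffeomorphism $\phi$ we write $U_\phi u=u\circ\phi$.

**Theorem 1.**

(i) *If two generators satisfy $e^{\tau L_0}=e^{\tau L_1}$ for some $\tau>0$, then $a_0=a_1$.*

*In (ii) and (iii), all generators have smooth coefficients.*

(ii) *The diffeomorphisms $\phi$ with $U_\phi P=PU_\phi$ form a compact Lie group $G$. Let $\mathfrak g$ be its Lie algebra of vector fields. Then $L=L_*+V_0$, where $L_*$ is a $G$-invariant generator and $V_0\in\mathfrak g$. The aliases of $L$ are exactly*
$$L_*+V,\qquad V\in\mathfrak g,\quad \exp(\tau V)=\exp(\tau V_0).$$

(iii) *If $L$ has no symmetry, it is identified for every $\tau>0$. If $L$ has a symmetry, it has infinitely many aliases for every $\tau>0$.*

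In particular, identifiability does not depend on the sampling interval. Here are two examples.

- If $g$ has no nonzero Killing field, every drift is identified. This holds for generic $g$ on a closed manifold with $d\geq2$ [5].
- For $a=I$ on a flat torus, $b$ is identified unless it is constant along some fixed direction.

Compactness cannot simply be dropped, because of the linear aliasing of [10, 17]. On $\mathbb R^2$, take $b_i(x)=A_ix$ and $a_i=-(A_i+A_i^\top)/2$, where
$$A_0=-I,\qquad A_1=-I+\begin{pmatrix}0&2\\-1/2&0\end{pmatrix}.$$
The matrices $a_0\ne a_1$ are positive definite. Both processes have invariant law $N(0,I)$, and $e^{2\pi A_0}=e^{2\pi A_1}$. Hence their transition laws agree at $\tau=2\pi$.

### 1.3 Minimax rates

Now let $M$ be a flat torus or the closure of a bounded smooth domain in $\mathbb R^d$. We observe $X_0,X_\tau,\dots,X_{N\tau}$ in stationarity. The loss is measured on a nonempty open set $\Omega$ whose closure avoids $\partial M$. On the torus one may take $\Omega=M$. Put
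$$\mathcal B=\{\theta=(a,b):\ \|a\|_\alpha\le R,\ \|b\|_\beta\le R,\ a\ge R^{-1}I\}.$$
The norms are either Hölder norms with $\alpha,\beta>2d+5$, or $L^2$-Sobolev norms with $\alpha,\beta>5d/2+5$. An integer Hölder index $k$ means $C^{k-1,1}$. We give $\mathcal B$ the topology of $C^{2d+5}$, in which it is compact.

Call $\theta$ *nonresonant* if $\lambda\mapsto e^{\tau\lambda}$ is injective on the spectrum of $L_\theta$. Every $\theta$ is nonresonant for all but countably many $\tau$. Call $\theta$ *isotropic* if $a=fI$ for a scalar function $f$.

**Theorem 2.** *Let $\Theta_0\subset\Theta\subset\mathcal B$ be closed sets. Assume one of the following:*

- (A) *every member of $\Theta_0$ is nonresonant and has no symmetry;*
- (B) *every member of $\Theta$ is reversible, and $\Theta_0=\Theta$.*

*Then there are a neighbourhood $\Theta_1$ of $\Theta_0$ in $\Theta$ and estimators such that, uniformly on $\Theta_1$,*
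$$\mathbb E_\theta\|\hat a-a\|_{L^2(\Omega)}\lesssim N^{-\frac{\alpha}{2\alpha+4+d}},\qquad 
\mathbb E_\theta\|\hat b-b\|_{L^2(\Omega)}\lesssim N^{-\frac{\beta}{2\beta+4+d}}. \tag{1}$$
*If all members of $\Theta$ are isotropic, the rate for $a$ improves to*
$$N^{-\frac{\alpha}{2\alpha+2+d}}. \tag{2}$$

**Theorem 3.** *Let $\theta_0$ be smooth and satisfy the inequalities defining $\mathcal B$ strictly. Let $\mathcal N$ be any neighbourhood of $\theta_0$ in $\mathcal B$.*

(i) *If $d\ge2$, the minimax risks over $\mathcal N$ are at least constant multiples of the rates (1). If $\theta_0$ is reversible and $\beta=\alpha-1$, this holds over the reversible members of $\mathcal N$.*

(ii) *Let $d\ge1$ and $\beta=\alpha-1$, and let $\theta_0$ be isotropic. Over the isotropic members of $\mathcal N$, the minimax risks are at least constant multiples of (2) for $a$ and of (1) for $b$. If $L_{\theta_0}$ has the form $\nabla\cdot(f\nabla)$, this holds over the members of that form.*

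For $d\ge2$, the rates (1) are therefore the exact local minimax rates near every such $\theta_0$ that is nonresonant and has no symmetry. When $\beta=\alpha-1$, they are also the global minimax rates on the reversible class.

In the model of [1, 16], the minimax rate is (2), which improves the numerator of the exponent from $\alpha-1$ to $\alpha$. For $d=1$ we recover the rates of [7]. For $d\ge2$, estimating a diffusion matrix is ill-posed of degree two, whereas estimating a scalar diffusivity is ill-posed of degree one.

The smoothness thresholds are higher than those in [1, 7], and I have not optimised them. The estimators depend on the parameter class.

### 1.4 Method

The starting point is the idea of [7, 12]: $P$ and $L$ share their eigenfunctions, and the eigenvalue equation is linear in the coefficients.

For Theorem 1, linearity shows that the midpoint of two aliases also preserves the generalised eigenspaces of $P$. Taking real parts of traces on these spaces removes the ambiguity of the logarithm. Weyl's law and the strict convexity of Riemannian volume then force $a_0=a_1$.

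For Theorem 2, we solve the eigenvalue equations pointwise. The use of several eigenfunctions to avoid degeneracy follows [1]. Recovering coefficients from the derivatives of several solutions is in the spirit of [2, 3].

For Theorem 3, we follow [7] in perturbing $L$ without changing its invariant law. For $L=\nabla\cdot(f\nabla)$, a version of Lemma 9 appears in [16].

## 2. Spectral preliminaries

A generator has compact resolvent and generates an analytic semigroup on $L^2$. So $P_t$ is compact and injective, and each right half-plane contains only finitely many eigenvalues of $L$.

Let $E_\lambda$ be the generalised eigenspace of $L$ at $\lambda$, and let $\mathcal E$ be the linear span of all the $E_\lambda$. We use three classical results. Below, HS stands for Hilbert–Schmidt.

- **Weyl's law.** As $t\downarrow0$, $\operatorname{tr}e^{t\Delta_g}\sim(4\pi t)^{-d/2}\operatorname{Vol}(a)$, where $\operatorname{Vol}(a)=\int_M(\det a)^{-1/2}dx$. The Lipschitz case follows from the smooth case by uniform approximation of $g$ and the min–max principle.
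- **Weyl's inequality and Lidskii's theorem** [8, Chs. II–III]. If $T$ is HS with eigenvalues $\kappa_j$, counted with algebraic multiplicity, then $\sum|\kappa_j|^2\le\|T\|_{HS}^2$ and $\sum\kappa_j^2=\operatorname{tr}T^2$.
- **Keldysh's theorem** [8, §V.10]. If $A$ is self-adjoint with resolvent in a Schatten class and $B$ is $A$-compact, the generalised eigenvectors of $A+B$ span a dense subspace. In particular, $\mathcal E$ is dense in $L^2$.

For $\kappa\neq0$, let $F_\kappa$ be the generalised eigenspace of $P_t$ at $\kappa$. It is finite-dimensional and invariant under the semigroup. Hence it lies in $\operatorname{dom}L$ and is invariant under $L$. Linear algebra gives
$$F_\kappa=\bigoplus_{e^{t\lambda}=\kappa}E_\lambda. \tag{3}$$

The next lemma is a form of the non-self-adjoint Weyl law of Carleman and Keldysh. We include a proof.

**Lemma 4.** *Let $Z_L(t)=\sum_\lambda(\dim E_\lambda)\,e^{t\operatorname{Re}\lambda}$. Then $(4\pi t)^{d/2}Z_L(t)\to\operatorname{Vol}(a)$ as $t\downarrow0$.*

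*Proof.* Work in $L^2(\mathrm{vol}_g)$, where $S_t=e^{t\Delta_g}$ is a self-adjoint contraction. For $t\le1$,
$$\|BS_t\|\le Ct^{-1/2},\qquad\|S_t\|_{HS}\le Ct^{-d/4},\qquad\|BS_t\|_{HS}\le Ct^{-1/2-d/4}.$$
Iterating Duhamel's formula gives
$$P_t-S_t=\sum_{k\ge1}\int_{t_0+\dots+t_k=t}S_{t_0}(BS_{t_1})\cdots(BS_{t_k})\,dt_1\cdots dt_k .$$
In each product, some $t_j$ is at least $t/(k+1)$. Estimate that factor in HS norm and the others in operator norm. This gives
$$\|P_t-S_t\|_{HS}\le\sum_{k\ge1}C^{k+1}\Big(\frac{k+1}{t}\Big)^{d/4}\frac{(\pi t)^{k/2}}{\Gamma(1+k/2)}=O(t^{1/2-d/4}).$$

Put $T=P_{t/2}$. By (3), Lidskii's theorem and Weyl's inequality,
$$|\operatorname{tr}T^2|\le Z_L(t)\le\|T\|_{HS}^2 .$$
Both outer terms equal $\operatorname{tr}S_t+O(t^{1/2-d/2})$. Weyl's law finishes the proof. ∎

## 3. Proof of Theorem 1(i)

Let $e^{\tau L_0}=e^{\tau L_1}=P$. From now on, $F_\kappa$ denotes the generalised eigenspace of $P$, and $n_\kappa=\dim F_\kappa$. By (3), both generators preserve $F_\kappa$, and all their eigenvalues on it have real part $\tau^{-1}\log|\kappa|$. Thus
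$$Z_{L_0}(t)=Z_{L_1}(t)=\sum_\kappa n_\kappa|\kappa|^{t/\tau}. \tag{4}$$

Let $\bar L$ be the generator with coefficients $\bar a=(a_0+a_1)/2$ and $\bar b=(b_0+b_1)/2$. The boundary condition is linear in $a$, so
$$F_\kappa\subset\operatorname{dom}L_0\cap\operatorname{dom}L_1\subset\operatorname{dom}\bar L .$$
Hence $\bar L$ preserves $F_\kappa$. We do not know that $L_0$ and $L_1$ commute, but linearity of the trace gives
$$\operatorname{Re}\operatorname{tr}(\bar L|_{F_\kappa})=n_\kappa\tau^{-1}\log|\kappa| .$$
If $\lambda_1,\dots,\lambda_{n_\kappa}$ are the eigenvalues of $\bar L|_{F_\kappa}$, Jensen's inequality yields
$$\sum_je^{t\operatorname{Re}\lambda_j}\ge n_\kappa|\kappa|^{t/\tau}.$$

The spaces $F_\kappa$ are linearly independent. So, when we sum over $\kappa$, no eigenvalue of $\bar L$ is counted more often than its algebraic multiplicity. By (4), $Z_{\bar L}(t)\ge Z_{L_0}(t)=Z_{L_1}(t)$. Lemma 4 now gives
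$$\operatorname{Vol}(\bar a)\ge\operatorname{Vol}(a_0)=\operatorname{Vol}(a_1). \tag{5}$$

On the other hand, $\log\det$ is strictly concave on positive definite matrices. Therefore, pointwise,
$$(\det\bar a)^{-1/2}\le(\det a_0\det a_1)^{-1/4}\le\tfrac12(\det a_0)^{-1/2}+\tfrac12(\det a_1)^{-1/2},$$
and the first inequality is strict wherever $a_0\ne a_1$. Integrating contradicts (5) unless $a_0=a_1$ everywhere. ∎

## 4. Proof of Theorem 1(ii) and (iii)

We use two standard facts. First, the transition density is strictly positive. So $P$ has a unique invariant law $\mu$, which is invariant for the whole semigroup and has a smooth positive density on $M$.

Second, $\operatorname{Isom}(M,g)$ is a compact Lie group acting smoothly [15]. If $\partial M\neq\emptyset$, apply [15] to the interior. Smoothness extends to the boundary because isometries have the form $(y,r)\mapsto(\phi(y),r)$ in boundary normal coordinates.

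**Step 1: $G$ is a compact Lie group.** For $\phi\in G$, the operator $L^\phi=U_\phi LU_\phi^{-1}$ is a generator with metric $\phi^*g$, and it is an alias of $L$. By part (i), $\phi^*g=g$. Thus $G$ is a subgroup of $\operatorname{Isom}(M,g)$. It is closed, since commuting with $P$ is preserved under uniform limits.

**Step 2: every alias $L'$ lies in $L+\mathfrak g$.** By part (i), $V=L'-L$ is a vector field and $\operatorname{dom}L'=\operatorname{dom}L$.

Both semigroups preserve $\mu$, so $\int Vu\,d\mu=0$ for $u\in\operatorname{dom}L$. By density this holds for all $u\in H^1$. The divergence theorem gives first $\operatorname{div}(\mu V)=0$ and then $n\cdot V=0$ on $\partial M$. So $V$ has a flow on $M$.

Both $L$ and $L'$ preserve $F_\kappa$ and commute with $P$ there. The same is therefore true of $V$. The elements of $F_\kappa$ are smooth, and uniqueness for the transport equation gives
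$$u\circ\exp(tV)=e^{tV|_{F_\kappa}}u,\qquad u\in F_\kappa .$$
Hence $U_{\exp(tV)}$ commutes with $P$ on $\mathcal E$, and by density on $L^2$. So $V\in\mathfrak g$.

**Step 3: averaging.** By Step 2, $L^\phi-L\in\mathfrak g$ for every $\phi\in G$. Averaging over Haar measure gives a $G$-invariant generator
$$L_*=\int_GL^\phi\,d\phi=L-V_0,\qquad V_0\in\mathfrak g .$$
For $V\in\mathfrak g$, the flow of $V$ commutes with $L_*$, so
$$e^{\tau(L_*+V)}=e^{\tau L_*}U_{\exp(\tau V)} .$$
Since $e^{\tau L_*}$ is injective, $L_*+V$ is an alias of $L$ exactly when $\exp(\tau V)=\exp(\tau V_0)$. Together with Step 2, this proves (ii).

**Step 4: the dichotomy.** Suppose $L$ has an alias other than itself. Then $\mathfrak g\ne0$. If $V_0\ne0$, then $V_0$ is a symmetry of $L=L_*+V_0$. If $V_0=0$, every nonzero element of $\mathfrak g$ is a symmetry.

Conversely, let $V$ be a symmetry. The second-order part of $[V,L]$ is the Lie derivative of $a$ along $V$. So $V$ is a Killing field, hence smooth, and its flow preserves $L$. The closure of this flow in $\operatorname{Isom}(M,g)$ is a nontrivial torus that preserves $L$.

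For any $\tau$, the Lie algebra of this torus contains some $W\ne0$ with $\exp(\tau W)=\mathrm{id}$. Then
$$e^{\tau(L+kW)}=e^{\tau L}U_{\exp(k\tau W)}=e^{\tau L}\qquad\text{for all }k\in\mathbb Z .$$
This proves (iii). ∎

## 5. Proof of Theorem 2

Put $s=2d+5$ and $r=(d+5)/2$. Then $2r+d=s$, $H^s\subset C^4$, and $H^r\subset C^2$ is a Banach algebra. Adjoints refer to Lebesgue measure, and $\|\cdot\|_{op}$ is the operator norm on $L^2$.

Fix a compact set $K$ in the interior of $M$, and a smooth cutoff $\zeta$ supported in the interior of $K$ with $\zeta=1$ on $\Omega$. On the torus take $K=M$ and $\zeta=1$. For Fourier analysis we regard $M$ as a subset of a flat torus $\mathbb T$.

### 5.1 Standard uniform estimates

The following facts hold uniformly on $\mathcal B$.

**(U1) Regularity.** Elliptic regularity [9, Ch. 2] gives
$$\|u\|_{H^{k+2}}\lesssim\|Lu\|_{H^k}+\|u\|_{L^2},\qquad u\in\operatorname{dom}L,\quad 0\le k\le s-2,$$
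and likewise for $L^*$ on its domain. By analyticity, $P_t$, $P_t^*$ and their time derivatives are bounded from $L^2$ to $H^s$, locally uniformly in $t>0$.

**(U2) Mixing.** By the parabolic Harnack inequality, the transition density $p_\theta$ at time $\tau$ is bounded above and below by positive constants. The same holds for the invariant density $\mu_\theta=P^*\mu_\theta$, which is also bounded in $H^s$.

Since $p_\theta(x,y)\ge\delta\mu_\theta(y)$ for some $\delta>0$, the operator $P$ contracts centred functions in $L^2(\mu_\theta)$ by the factor $1-\delta$. Summing covariances gives
$$\operatorname{Var}_\theta\Big(\frac1N\sum_{k=1}^N\chi(X_{(k-1)\tau},X_{k\tau})\Big)\lesssim\frac{\|\chi\|_{L^2(M\times M)}^2}{N}. \tag{6}$$

**(U3) Continuity.** The forms of the operators $-L_\theta$ have common domain $H^1$. They are uniformly sectorial and depend continuously on $\theta$. So the spectra lie in a fixed sector, and the resolvents and the operators $e^{tL_\theta}$ are norm-continuous in $\theta$ [13, Chs. VI, IX]. By uniqueness and the $H^s$ bound, $\mu_\theta$ is continuous in $L^2$. In particular, the reversible members of $\mathcal B$ form a closed set.

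### 5.2 Eigenfunctions determine the coefficients

Let $\mathcal W=\mathrm{Sym}_d\times\mathbb R^d$ and $\mathcal Ju=(\nabla^2u,\nabla u)$, so that $L_\theta u=\theta\cdot\mathcal Ju$. Put $E(\rho)=\bigoplus_{\operatorname{Re}\lambda>-\rho}E_\lambda$. This finite-dimensional space is closed under complex conjugation.

**Lemma 5.** *Let $\theta\in\mathcal B$, and let $K'$ be a compact subset of the interior of $M$. For all large $\rho$, the vectors $\mathcal Ju(x)$, with $u\in E(\rho)$ real, span $\mathcal W$ at every $x\in K'$.*

*Proof.* Put $k=d+2$. By (U1), $\operatorname{dom}L^k$ embeds continuously in $H^{2k}\subset C^2$. It contains all smooth functions supported in the interior.

The isomorphism $(1-L)^k:\operatorname{dom}L^k\to L^2$ maps $\mathcal E$ onto itself. By Keldysh's theorem, $\mathcal E$ is therefore dense in $\operatorname{dom}L^k$. So every smooth function supported in the interior is a $C^2$-limit of elements of $\mathcal E$.

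At each interior point, finitely many real elements of $\mathcal E$ thus give a spanning set. They still span at nearby points, and compactness of $K'$ finishes the proof. ∎

**Lemma 6.** *Under (A) or (B), every $\theta\in\Theta_0$ is nonresonant and has no other alias in $\Theta$.*

*Proof.* Under (B), the spectrum is real. Moreover, $P$ determines $\mu$, and $\tau L$ is the self-adjoint logarithm of $P$ in $L^2(\mu)$.

Under (A), suppose that $L'\ne L$ is an alias in $\Theta$. By Theorem 1(i), $V=L'-L$ is a $C^s$ vector field. It is tangent to $\partial M$ by the argument in Step 2 of Section 4, which needs only a positive $C^1$ invariant density.

By nonresonance, each $F_\kappa$ is a single $E_\lambda$. On this space $P/\kappa$ is unipotent, so $L=\lambda+\tau^{-1}\log(P/\kappa)$ is a polynomial in $P$. Hence $L'$ commutes with $L$ on $\mathcal E$.

Thus $[V,L]$ annihilates $\mathcal E$. It is an operator of order at most two, with continuous coefficients and no zeroth-order term. By Lemma 5 it vanishes. So $V$ is a symmetry, contrary to (A). ∎

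### 5.3 Estimating the law of a pair

Write $P_\theta=e^{\tau L_\theta}$ and $Q_\theta=\mu_\theta P_\theta$. The kernel of $Q_\theta$ is the density of $(X_0,X_\tau)$. Both $Q_\theta$ and $Q_\theta^*$ are uniformly bounded from $L^2$ to $H^s$.

Let $\mathbb H$ be the Hilbert space of HS operators on real $H^r$. Since $r>d/2$, the inclusion $H^r\subset L^2$ is HS, and so $\|h\|_{\mathbb H}\lesssim\|h\|_{L^2\to H^r}$. By (U3) and interpolation, $\theta\mapsto Q_\theta\in\mathbb H$ is continuous.

Choose an orthonormal basis $(e_j)$ of $L^2$ such that
$$\|u\|_{H^t}^2\asymp\sum_jj^{2t/d}\langle u,e_j\rangle^2,\qquad 0\le t\le s .$$
The singular vectors of the embedding $H^s\subset L^2$ have this property, by interpolation and because the singular values are of order $j^{-s/d}$.

Let $J=\lceil N^{d/(2s)}\rceil$, and let $\pi$ be the projection onto the span of $e_1,\dots,e_J$. Define $\hat Q=\pi\hat Q\pi$ by
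$$\langle\hat Qe_k,e_j\rangle=\frac1N\sum_{i=1}^Ne_j(X_{(i-1)\tau})\,e_k(X_{i\tau}),\qquad j,k\le J .$$
Then $\mathbb E\hat Q=\pi Q_\theta\pi$. Writing $Q_\theta-\pi Q_\theta\pi=(1-\pi)Q_\theta+\pi Q_\theta(1-\pi)$, we obtain
$$\|Q_\theta-\mathbb E\hat Q\|_{L^2\to H^t}\lesssim J^{(t-s)/d},\qquad 0\le t\le s. \tag{7}$$
For $t=0$ the right side is at most $N^{-1/2}$. Using (7) with $t=r\le s/2$, together with (6), gives
$$\mathbb E\|\hat Q-Q_\theta\|_{\mathbb H}^2\lesssim J^{-s/d}+\frac1N\sum_{j,k\le J}(j/k)^{2r/d}\lesssim J^{-s/d}+\frac{J^{s/d}}N\lesssim N^{-1/2}. \tag{8}$$

### 5.4 From a smooth inverse to a rate

Let $(\xi_\theta)_{\theta\in\Theta}$ be a family of real functions on $M$. Say that it has *degree $\ell$* if the following holds for each $\theta_0\in\Theta_0$. There are a neighbourhood $U\subset\mathbb H$ of $Q_{\theta_0}$ and a smooth map $\Phi:U\to L^2(K)$ such that, uniformly over $\theta\in\Theta$ with $Q_\theta\in U$,
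$$\Phi(Q_\theta)=\xi_\theta|_K,\qquad|\langle\Phi'(Q_\theta)h,\psi\rangle|\lesssim\|h\|_{op}\|\psi\|_{H^\ell}. \tag{9}$$
Here $h$ is any bounded operator from $L^2$ to $H^r$, and $\psi\in H^\ell$ is any function supported in the interior of $K$.

**Lemma 7.** *If $(\xi_\theta)$ has degree $\ell$ and is bounded in $\|\cdot\|_\gamma$, there is an estimator with*
$$\mathbb E_\theta\|\hat\xi-\xi_\theta\|_{L^2(\Omega)}\lesssim N^{-\gamma/(2\gamma+2\ell+d)}$$
*uniformly on a neighbourhood of $\Theta_0$ in $\Theta$.*

*Proof.* We first glue the local maps. Cover the compact set $\{Q_\theta:\theta\in\Theta_0\}$ by finitely many open balls $U_i$. Take them so small that, on the concentric ball of triple radius, the map $\Phi_i$ satisfies (9) and has bounded derivatives up to order two.

Let $\eta_i$ be a smooth radial cutoff that equals $1$ on $U_i$ and vanishes outside the doubled ball. Put
$$\omega_i=\eta_i\prod_{j<i}(1-\eta_j),\qquad\Phi=\sum_i\omega_i\Phi_i,\qquad\Theta_1=\Big\{\theta\in\Theta:Q_\theta\in\bigcup_iU_i\Big\}.$$
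Then $\Phi$ is defined on all of $\mathbb H$ and has bounded second derivative. On $\bigcup U_i$ we have $\sum\omega_i=1$. For $\theta\in\Theta_1$, the terms of $\Phi'(Q_\theta)$ that contain $\omega_i'$ cancel, because every relevant $\Phi_i(Q_\theta)$ equals $\xi_\theta$. So (9) holds on $\Theta_1$.

By Taylor's formula and (8),
$$\Phi(\hat Q)=\xi_\theta+Y+\mathcal R,\qquad Y=\Phi'(Q_\theta)(\hat Q-Q_\theta),\qquad\mathbb E\|\mathcal R\|_{L^2(K)}\lesssim N^{-1/2}.$$

Fix $\psi$ and consider the functional $h\mapsto\langle\Phi'(Q_\theta)h,\psi\rangle$. The norm $\|h\|_{op}$ is at most the $L^2$ norm of the kernel of $h$. So, on operators $h=\pi h\pi$, this functional integrates the kernel against some $\chi\in\operatorname{span}\{e_j\otimes e_k:j,k\le J\}$ with $\|\chi\|_{L^2}\lesssim\|\psi\|_{H^\ell}$.

Its value at $\hat Q$ is the empirical mean of $\chi$. Now (6) bounds the variance, while (7) and (9) bound the bias. Hence
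$$\mathbb E\langle Y,\psi\rangle^2\lesssim\|\psi\|_{H^\ell}^2/N. \tag{10}$$

Let $\hat\xi$ be the Fourier series of $\zeta\Phi(\hat Q)$ on $\mathbb T$, truncated at frequency $m$. Apply (10) to $\zeta$ times each of the $O(m^d)$ retained trigonometric functions. This gives
$$\mathbb E\|\hat\xi-\zeta\xi_\theta\|_{L^2}\lesssim m^{-\gamma}+(m^{2\ell+d}/N)^{1/2}+N^{-1/2}.$$
Take $m=N^{1/(2\gamma+2\ell+d)}$. ∎

### 5.5 Constructing the inverse

Theorem 2 follows from Lemma 7 and the next lemma.

**Lemma 8.** *Every entry of $a$ and $b$ has degree $2$. If $a=fI$ throughout $\Theta$, then $\zeta f$ has degree $1$.*

*Proof.* Fix $\theta_0\in\Theta_0$. The operator $Q_\theta$ determines $\mu_\theta=Q_\theta1$, and hence $P_\theta$. By Lemma 6 and compactness of $\Theta$, the convergence $Q_\theta\to Q_{\theta_0}$ implies $\theta\to\theta_0$. So, by shrinking $U$, we may assume that $\theta$ is as close to $\theta_0$ as needed.

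*Choosing the logarithm.* Take $\rho$ as in Lemma 5 for $\theta_0$ and $K$, with no eigenvalue on the line $\operatorname{Re}z=-\rho$. Let $\varphi_1,\dots,\varphi_q$ be a real basis of $E(\rho)$.

Let $\mathcal O$ be a union of small open discs centred at the eigenvalues of $L_{\theta_0}$ in $\{\operatorname{Re}z>-\rho\}$, with disjoint closures inside that half-plane. By nonresonance, we may assume that $z\mapsto e^{\tau z}$ is injective near $\overline{\mathcal O}$. By (U3), every eigenvalue of $L_\theta$ with real part at least $-\rho$ lies in $\mathcal O$.

For $Q$ near $Q_{\theta_0}$, define $T(Q)u=Qu/Q1$ and
$$\Pi_k(Q)=\frac1{2\pi i}\oint_{\partial\mathcal O}z^k\,\tau e^{\tau z}\,\big(e^{\tau z}-T(Q)\big)^{-1}dz,\qquad k=0,1 .$$
We have $T(Q_\theta)=P_\theta$. The resolvents $R_z=(e^{\tau z}-P_\theta)^{-1}$, for $z\in\partial\mathcal O$, are uniformly bounded on $L^2$. The identity $R_z=e^{-\tau z}(1+P_\theta R_z)$ shows that they are also uniformly bounded on $H^r$ and $H^s$. Hence $\Pi_k$ is a smooth map from a neighbourhood of $Q_{\theta_0}$ into the bounded operators on $H^r$.

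By (3) and the holomorphic functional calculus, $\Pi_0(Q_\theta)$ is the spectral projection for the eigenvalues of $L_\theta$ in $\mathcal O$, and
$$\Pi_1(Q_\theta)=L_\theta\Pi_0(Q_\theta). \tag{11}$$

*Solving for the coefficients.* Put $u_i=\operatorname{Re}\Pi_0(Q)\varphi_i$ and $v_i=\operatorname{Re}\Pi_1(Q)\varphi_i$. Define, pointwise on $K$,
$$\Gamma=\sum_i\mathcal Ju_i\otimes\mathcal Ju_i,\qquad\Phi(Q)=\Gamma^{-1}\sum_iv_i\,\mathcal Ju_i .$$
At $Q_{\theta_0}$ we have $u_i=\varphi_i$, so $\Gamma$ is uniformly invertible on $K$. Since $H^r\subset C^2$, the map $\Phi$ is smooth near $Q_{\theta_0}$, with values in $C(K;\mathcal W)$. At $Q_\theta$, equation (11) gives $v_i=\theta\cdot\mathcal Ju_i$. Therefore $\Phi(Q_\theta)=\theta$ on $K$.

*The derivative.* Let a dot denote the derivative at $Q_\theta$ in the direction $h$. Then
$$\dot Tu=\mu_\theta^{-1}\big(hu-(h1)P_\theta u\big).$$
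Since $P_\theta:L^2\to L^\infty$ is bounded, $\|\dot T\|_{op}\lesssim\|h\|_{op}$. The derivative of the resolvent is $R_z\dot TR_z$, so
$$\|\dot u_i\|_{L^2}+\|\dot v_i\|_{L^2}\lesssim\|h\|_{op}. \tag{12}$$

Differentiate the identity $\sum_i(v_i-\Phi\cdot\mathcal Ju_i)\mathcal Ju_i=0$. Each bracket vanishes at $Q_\theta$, so
$$\dot\Phi=\sum_i(\dot v_i-\theta\cdot\mathcal J\dot u_i)\,\Gamma^{-1}\mathcal Ju_i .$$
At $Q_\theta$, the $u_i$ are bounded in $H^s\subset C^4$. Hence $\Gamma^{-1}\mathcal Ju_i$ is bounded in $C^2$ on $K$. Pair $\dot\Phi$ with $\psi$ and integrate by parts to remove the derivatives from $\dot u_i$. Then (12) gives (9) with $\ell=2$.

*The isotropic case.* Write $\mu=\mu_\theta$. For $\varphi\in C^\infty(\mathbb T)$, invariance gives $\int\mu\,L_\theta(\zeta\varphi)=0$. This rearranges to
$$\int\mu\zeta f\,(1-\Delta)\varphi=\int\mu\Big[f\big(\zeta\varphi+2\nabla\zeta\cdot\nabla\varphi+\varphi\Delta\zeta\big)+b\cdot\nabla(\zeta\varphi)\Big].$$
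Since $f=\operatorname{tr}(a)/d$, the right side is $\langle\mu\theta,\mathcal A\varphi\rangle$ for a fixed first-order operator $\mathcal A$. Its coefficients are smooth and supported in $\operatorname{supp}\zeta$.

The operator $\mathcal S=\mathcal A(1-\Delta)^{-1}$ is bounded from $L^2$ to $L^2$ and from $H^1$ to $H^2$. The identity above says that $\mu\zeta f=\mathcal S^*(\mu\theta)$. Define
$$\Psi(Q)=(Q1)^{-1}\mathcal S^*\big((Q1)\Phi(Q)\big)\big|_K .$$
This map is smooth, and $\Psi(Q_\theta)=\zeta f$. In its derivative, the two terms containing $h1$ have $L^2$ norm $\lesssim\|h\|_{op}$. The remaining term, paired with $\psi$, satisfies
$$|\langle\dot\Phi,\mu\,\mathcal S(\psi/\mu)\rangle|\lesssim\|h\|_{op}\|\mu\,\mathcal S(\psi/\mu)\|_{H^2}\lesssim\|h\|_{op}\|\psi\|_{H^1}.$$
This is (9) with $\ell=1$. ∎

## 6. Proof of Theorem 3

Let $L_0=L_{\theta_0}$, and let $\mu$ be its smooth positive invariant density. For a smooth function $w$ supported in a fixed cube inside $\Omega$, put
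$$L_wu=L_0u+\mu^{-1}\nabla\cdot(H_w\nabla u).$$
We use three choices of the matrix field $H_w$. The first two require $d\ge2$, and their unlisted entries are zero. The exponent $\sigma$ is used at the end of the proof.

| Family | $H_w$ | $\mu(a_w-a_0)$ | $\mu(b_w-b_0)$ | $\sigma$ |
|---|---|---|---|---|
| 1 | $H_{11}=\partial_{22}w,\ H_{22}=\partial_{11}w,\ H_{12}=H_{21}=-\partial_{12}w$ | $H_w$ | $0$ | $\alpha+2$ |
| 2 | $H_{12}=-H_{21}=\partial_1w$ | $0$ | $(-\partial_{12}w,\partial_{11}w,0,\dots,0)$ | $\beta+2$ |
| 3 | $(\partial_1w)I$ | $(\partial_1w)I$ | $\nabla\partial_1w$ | $\alpha+1$ |

All three families preserve $\mu$ and the boundary condition. Families 1 and 3 preserve reversibility. Family 3 also preserves isotropy and the form $\nabla\cdot(f\nabla)$, for which $\mu$ is constant.

**Lemma 9.** *In each family, if $(a_w,b_w)\in\mathcal B$, the transition densities satisfy*
$$\|p_w-p_0\|_{L^2(M\times M)}\lesssim\|w\|_{L^2}.$$

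*Proof.* Consider the bilinear form
$$\mathfrak h(u,v)=\int v\,(L_w-L_0)u\,d\mu=-\int\nabla v\cdot H_w\nabla u .$$
It is symmetric or antisymmetric. Integration by parts writes it as a fixed finite linear combination of terms
$$\int w\,\partial^\gamma u\,\partial^\eta v,\qquad|\gamma|\le4,\quad|\eta|\le2. \tag{13}$$
For family 1, this uses $\operatorname{div}H_w=0$, which gives $\mathfrak h(u,v)=\int v\,H_w:\nabla^2u$.

Let $A:L^2\to H^s$ and $A':L^2\to H^2$ be bounded. Since $H^s\subset C^4$, we have $\sum_j|\partial^\gamma Ae_j(x)|^2\lesssim\|A\|^2$ for every $x$ and every $|\gamma|\le4$. By (13) and Parseval's identity,
$$\sum_{j,k}|\mathfrak h(Ae_j,A'e_k)|^2\lesssim\|A'\|^2\sum_{\gamma,j}\|w\,\partial^\gamma Ae_j\|_{L^2}^2\lesssim\|A\|^2\|A'\|^2\|w\|_{L^2}^2. \tag{14}$$
The same bound holds with the two arguments of $\mathfrak h$ exchanged.

Let $P_t=e^{tL_0}$, and let $\tilde P_t$ be the adjoint of $e^{tL_w}$ in $L^2(\mu)$. Duhamel's formula reads
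$$\langle(e^{\tau L_w}-e^{\tau L_0})u,v\rangle_\mu=\int_0^\tau\mathfrak h(P_tu,\tilde P_{\tau-t}v)\,dt .$$
Put $I_t=\int_0^tP_{t'}\,dt'$. Since $L_0I_t=P_t-1$, the operators $I_t:L^2\to H^2$ are uniformly bounded for $t\le\tau$. Integrating by parts in time, the integral over $[0,\tau/2]$ equals
$$\mathfrak h(I_{\tau/2}u,\tilde P_{\tau/2}v)+\int_0^{\tau/2}\mathfrak h\big(I_tu,\tilde P'_{\tau-t}v\big)\,dt,$$
where $\tilde P'$ is the time derivative of $\tilde P$.

By (U1) and (14), this bilinear form has HS norm $\lesssim\|w\|_{L^2}$. The integral over $[\tau/2,\tau]$ is treated in the same way, using the primitive of $\tilde P_t$ and the elliptic estimate for $L_w^*$. Finally, the HS norm of the whole form is the $L^2$ norm of $\mu(x)(p_w-p_0)(x,y)$. ∎

All these chains start from $\mu$. The Markov property, the bound of Kullback–Leibler divergence by $\chi^2$ divergence, and (U2) give
$$\mathrm{KL}(\mathbb P_w^N\,\|\,\mathbb P_0^N)\le N\iint\mu(x)\frac{(p_w-p_0)^2}{p_0}\,dx\,dy\lesssim N\|w\|_{L^2}^2. \tag{15}$$

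Fix a nonzero $\varphi\in C_c^\infty((0,1)^d)$, and let $m=N^{1/(2\sigma+d)}$. Choose $\nu\asymp m^d$ disjoint cubes $x_k+(0,1/m)^d$ inside the fixed cube. For $\omega\in\{0,1\}^\nu$, set
$$w_\omega(x)=\varepsilon m^{-\sigma}\sum_{k=1}^\nu\omega_k\,\varphi(m(x-x_k)).$$

We have $\|w_\omega\|_t\lesssim\varepsilon m^{t-\sigma}$ for each fixed $t\ge0$. Hence, for small fixed $\varepsilon$ and large $N$, all the resulting parameters lie in $\mathcal N$. For family 3 this uses $\beta=\alpha-1$. By (15), the divergences from $\mathbb P_0^N$ are $\lesssim\varepsilon^2Nm^{-2\sigma}=\varepsilon^2m^d$.

The Varshamov–Gilbert lemma [18, Lemma 2.9] gives at least $2^{\nu/8}$ vectors $\omega$, including $0$, at pairwise Hamming distance at least $\nu/8$. The bumps have disjoint supports. So the corresponding coefficients are separated in $L^2(\Omega)$ by at least a constant times:

- $\varepsilon m^{-\alpha}$ in $a$, for families 1 and 3;
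- $\varepsilon m^{-\beta}$ in $b$, for families 2 and 3.

For small $\varepsilon$, the divergences are at most $1/16$ of the logarithm of the number of alternatives. By [18, Theorem 2.5], the minimax risk is then at least a constant times the separation.

Now insert the values of $\sigma$. Families 1 and 2 give the two rates in (1). When $\beta=\alpha-1$, family 3 gives the rate (2) for $a$ and the rate (1) for $b$. The reversible statement follows from families 1 and 3, and part (ii) follows from family 3. ∎

## References

1. G. S. Alberti, D. Barnes, A. Jambhale, R. Nickl. On low frequency inference for diffusions without the hot spots conjecture. arXiv:2410.19393.
2. G. Bal, G. Uhlmann. Reconstruction of coefficients in scalar second-order elliptic equations from knowledge of their solutions. *Comm. Pure Appl. Math.* 66 (2013).
3. D. Crommelin, E. Vanden-Eijnden. Diffusion estimation from multiscale data by operator eigenpairs. *Multiscale Model. Simul.* 9 (2011).
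4. D. Duffie, P. Glynn. Estimation of continuous-time Markov processes sampled at random time intervals. *Econometrica* 72 (2004).
5. D. Ebin. The manifold of Riemannian metrics. *Proc. Sympos. Pure Math.* 15 (1970).
6. M. Giordano, S. Wang. Statistical algorithms for low-frequency diffusion data: a PDE approach. arXiv:2405.01372.
7. E. Gobet, M. Hoffmann, M. Reiß. Nonparametric estimation of scalar diffusions based on low frequency data. *Ann. Statist.* 32 (2004).
8. I. Gohberg, M. Krein. *Introduction to the Theory of Linear Nonselfadjoint Operators.* AMS, 1969.
9. P. Grisvard. *Elliptic Problems in Nonsmooth Domains.* Pitman, 1985.
10. L. P. Hansen, T. Sargent. The dimensionality of the aliasing problem in models with rational spectral densities. *Econometrica* 51 (1983).
11. L. P. Hansen, J. Scheinkman. Back to the future: generating moment implications for continuous-time Markov processes. *Econometrica* 63 (1995).
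12. L. P. Hansen, J. Scheinkman, N. Touzi. Spectral methods for identifying scalar diffusions. *J. Econometrics* 86 (1998).
13. T. Kato. *Perturbation Theory for Linear Operators.* Springer, 1995.
14. J. Koskela, D. Spanò, P. Jenkins. Consistency of Bayesian nonparametric inference for discretely observed jump diffusions. arXiv:1506.04709.
15. S. Myers, N. Steenrod. The group of isometries of a Riemannian manifold. *Ann. of Math.* 40 (1939).
16. R. Nickl. Consistent inference for diffusions from low frequency measurements. *Ann. Statist.* 52 (2024).
17. P. C. B. Phillips. The problem of identification in finite parameter continuous time models. *J. Econometrics* 1 (1973).
18. A. Tsybakov. *Introduction to Nonparametric Estimation.* Springer, 2009.
19. Z. Zeng, Z. Yue, A. Mauroy, J. Gonçalves, Y. Yuan. A sampling theorem for exact identification of continuous-time nonlinear dynamical systems. arXiv:2204.14021.
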